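# Carleson measures, Hankel operators and the failure of weak factorization on Hardy spaces of bounded symmetric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Nehari's theorem and the weak factorization $H^1=H^2\odot H^2$ fail on every irreducible bounded symmetric domain other than the ball. Some compact Hankel operator has no symbol in $L^t$ for any $t>2$, and $H^2\odot H^2$ contains $H^s$ only when $s\ge2$. We also show that the Carleson measures of $H^p$ depend on $p$.

## 1. Introduction

Let $D\subset\mathbb C^d$ be an irreducible bounded symmetric domain of rank $r$, in its circled realization. The domains of rank one are the Euclidean balls. The first example of rank two is the Lie ball of $\mathbb C^3$, which is biholomorphic to the tube over the Lorentz cone.

We write $\Sigma$ for the Shilov boundary of $D$, and $\sigma$ for the probability measure on $\Sigma$ invariant under the linear automorphisms of $D$. For $0<p\le\infty$, the Hardy space $H^p=H^p(D)$ consists of the holomorphic functions with
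$$\|f\|_p=\sup_{0<\tau<1}\|f(\tau\,\cdot)\|_{L^p(\sigma)}<\infty .$$
The space $\mathcal P$ of holomorphic polynomials is dense in $H^p$ for $p<\infty$. A positive measure $\mu$ on $D$ is a *Carleson measure* for $H^p$ if $H^p$ embeds continuously in $L^p(\mu)$.

Let $S:L^2(\sigma)\to H^2$ be the Szegő projection. The small Hankel operator with symbol $b\in L^2(\sigma)$ is
$$h_bf=S(b\bar f),\qquad f\in\mathcal P .$$
It satisfies $\langle g,h_bf\rangle=\int fg\bar b\,d\sigma$. More generally, a linear functional $\Lambda$ on $\mathcal P$ defines a Hankel form, whose norm on $H^p\times H^p$ is
$$\|\Lambda\|_{(p)}=\sup\{|\Lambda(fg)|:\ f,g\in\mathcal P,\ \|f\|_p,\|g\|_p\le1\}.$$
We call $b\in L^1(\sigma)$ a *symbol* of $\Lambda$ if $\Lambda(h)=\int h\bar b\,d\sigma$ for all $h\in\mathcal P$. Symbols are not unique.

The weak product $H^p\odot H^q$ is the space of sums $\sum_jf_jg_j$ with $\sum_j\|f_j\|_p\|g_j\|_q<\infty$, normed by the infimum of the latter quantity. For $p,q\ge2$ it is a Banach space continuously embedded in $H^1$.

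We are concerned with the question whether $H^1=H^2\odot H^2$ in higher rank. By duality, this asks whether every bounded Hankel operator has a bounded symbol. Russo's survey [25] describes this circle of problems on bounded symmetric domains.

We follow the scheme used by Nana and Sehba [20] for Bergman spaces, which goes back to Luecking [19] and Pau–Zhao [23]. One tests an estimate on random sums of reproducing kernels, keeps the diagonal terms given by Khinchine's inequality, and passes to weak products by duality. Here the kernels are Szegő kernels, and their boundary values concentrate on sets which overlap as in a Besicovitch set. This overlap lowers the $H^s$ norm for $s<2$, while the associated measure still satisfies a Carleson estimate on $H^2$.

## 2. Statement of results

We begin with Carleson measures. They do not depend on $p$ in the ball, by Hörmander's theorem [15], or in the bidisc, by Chang's theorem [10]. For tubes over symmetric cones, some families of Carleson measures and some embeddings with a gain of exponent were obtained in [6, 7]. We prove the following.

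**Theorem 2.1.** *Let $r\ge2$. There is a finite positive measure $\mu$ on $D$ such that $H^2$ embeds compactly in $L^2(\mu)$, while $H^s\not\subset L^t(\mu)$ for all $0<s<2$ and all $t>0$.*

We turn to Hankel operators. Bounded Hankel operators have bounded symbols in the disc (Nehari [21]) and in the ball (Coifman, Rochberg and Weiss [12]). See [17] for strictly pseudoconvex domains. Counterexamples are known on the infinite polydisc [22], and for Paley–Wiener spaces of the disc and of other curved convex sets [8, 1, 3].

The construction in [8] splits the operator into orthogonal pieces attached to distinct extreme points of the spectrum. When the spectrum is a cone, the corresponding pieces all meet at the vertex, and that argument does not apply. To our knowledge the question had not been decided for any irreducible domain of rank at least two.

**Theorem 2.2.** *Let $r\ge2$, $2\le p<\infty$ and $\frac1p+\frac1{p'}=1$. There is a functional $\Lambda$ with $\|\Lambda\|_{(p)}<\infty$ which has no symbol in $L^t(\sigma)$ for any $t>p'$. Its Hankel form is a norm limit of Hankel forms of finite rank.*

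*In particular, some compact Hankel operator on $H^2$ has no symbol in $\bigcup_{t>2}L^t(\sigma)$.*

The exponent is sharp. Taking $g=1$ and applying the Hahn–Banach theorem shows that a symbol in $L^{p'}(\sigma)$ always exists.

For Bergman spaces, weak factorization theorems hold in every rank [11], and also for exponents greater than one [23, 20]. For Hardy spaces, only the trivial inclusions hold.

**Theorem 2.3.** *Let $r\ge2$, $2\le p<\infty$, $p\le q\le\infty$ and $s>0$. Then*
$$H^s\subset H^p\odot H^q\quad\text{if and only if}\quad s\ge p .$$
*In particular, $H^s\ne H^{2s}\odot H^{2s}$ for every $1\le s<\infty$.*

**Corollary 2.4.** *For an irreducible bounded symmetric domain $D$, these conditions are equivalent:*

(a) *$D$ is a ball;*

(b) *$H^1=H^2\odot H^2$;*

(c) *every bounded Hankel operator on $H^2$ has a bounded symbol;*

(d) *$H^1$ and $H^2$ have the same Carleson measures.*

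**Corollary 2.5.** *Let $\mathcal D$ be an irreducible symmetric Siegel domain of rank at least two, for instance the tube over a Lorentz cone. If $2\le p,q<\infty$ and $\frac1s=\frac1p+\frac1q$, then $H^s(\mathcal D)\ne H^p(\mathcal D)\odot H^q(\mathcal D)$.*

The three theorems pass to $D\times D'$ for any bounded symmetric domain $D'$, because $f\mapsto f(\cdot,0)$ is a contractive multiplicative projection. Products of balls lie outside our method; see [2] for recent work on the bidisc. We also do not treat weak products with a factor $H^p$, $p<2$.

Below, $\lesssim$ denotes an inequality up to a constant, and $\simeq$ a two-sided one. Constants may depend on $D$, on the exponents and on an auxiliary integer $m$. They never depend on the depth $n$ of the construction.

## 3. Notions and auxiliary results

### 3.1. The Siegel realization

We use the following standard description [13, 16, 18]. There is a simple Euclidean Jordan algebra $V$ of rank $r$, with unit $e$, cone $\Omega$, trace form $(\cdot|\cdot)$, determinant $\Delta$ and quadratic representation $P$. There is also a Hermitian space $U$, possibly zero, with a unital Jordan homomorphism $R:V\to\operatorname{Herm}(U)$. Define $\Phi:U\times U\to V_{\mathbb C}$ by $(x|\Phi(\zeta,\omega))=\langle R(x)\zeta,\omega\rangle$. The Cayley transform identifies $D$ with
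$$\mathcal D=\{(z,\zeta)\in V_{\mathbb C}\times U:\ \operatorname{Im}z-\Phi(\zeta,\zeta)\in\Omega\}.$$

The group $N=V\times U$ has the product
$$(x,\zeta)(\tilde x,\omega)=(x+\tilde x+2\operatorname{Im}\Phi(\zeta,\omega),\ \zeta+\omega).$$
Lebesgue measure $dw$ is its two-sided Haar measure. It acts on $\overline{\mathcal D}$ by
$$(x,\zeta)\cdot(z,\omega)=(z+x+2i\Phi(\omega,\zeta)+i\Phi(\zeta,\zeta),\ \omega+\zeta).$$
For $a\in V$ put $\delta_a(z,\zeta)=(P(a)z,R(a)\zeta)$. If $a\in\Omega$, then $\delta_a$ is an automorphism of both $\mathcal D$ and $N$.

For a function $F$ on $\overline{\mathcal D}$, for $y\in\overline\Omega$ and $w=(x,\zeta)\in N$, we write
$$F_y(w)=F(w\cdot(iy,0))=F(x+i\Phi(\zeta,\zeta)+iy,\ \zeta).$$

Let $\mathcal A$ be the algebra of bounded continuous functions on $\overline{\mathcal D}$ which are holomorphic in $\mathcal D$. Through the Cayley transform, $\mathcal P\subset\mathcal A\subset H^\infty$. Put
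$$J(z,\zeta)=\Delta(e-iz)^{-1},\qquad k=cJ^{d/r},$$
with $c>0$ such that $\int_N|k_0|^2dw=1$. Then $k$ is the normalized Szegő kernel at $(ie,0)$. By [16], $\sigma$ corresponds to $|k_0|^2dw$, so that
$$\|f\|_p^p=\int_N|f_0|^p|k_0|^2\,dw,\qquad f\in\mathcal A. \tag{3.1}$$

For $y\in\Omega$, the spectral theorem gives $|\Delta(y-ix)|\ge\Delta(y)$. Moreover, $|\Delta(y-ix)|$ increases with $y$ in the order of the cone, since the gradient of its logarithm is $\operatorname{Re}(y-ix)^{-1}\in\Omega$. Hence $|J_0(x,\zeta)|^{-1}$ dominates both $1+|\zeta|^2$ and $(1+|x|^2)^{1/2}$. Thus $J\in\mathcal A$ has no zeros on $\overline{\mathcal D}$, and
$$|J|\le1,\qquad |J_0(w)|\lesssim(1+|w|)^{-1}. \tag{3.2}$$

### 3.2. A curve of extreme rays

From now on $r\ge2$. Choose orthogonal primitive idempotents $e_1,e_2$, and an element $e_{12}$ of their joint Peirce space with $e_{12}^2=e_1+e_2$. These span a copy of the real symmetric $2\times2$ matrices. We write
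$$x=x_1e_1+x_2e_{12}+x_3e_2+x',$$
with $x'$ orthogonal to this span. Thus $x_1=(x|e_1)$ and $x_2=\frac12(x|e_{12})$.

For $u\in\mathbb R$ put
$$y_u=e_1+ue_{12}+u^2e_2\in\overline\Omega,\qquad \pi_u=y_u/(1+u^2).$$
Then $\pi_u$ is a primitive idempotent, so $P(\pi_u)V=\mathbb Ry_u$. With $R_j=R(e_j)$ and $E=R(e_{12})$, define
$$\theta(\zeta)=\operatorname{Im}\langle ER_1\zeta,\zeta\rangle,\qquad \psi_u(x,\zeta)=x_2+\theta(\zeta)-ux_1 .$$
For tube domains, $\theta=0$.

**Lemma 3.1.** *If $w\in N$ and $v\in\delta_{\pi_u}N$, then $\psi_u(wv)=\psi_u(w)$.*

*Proof.* The operators $R_1,R_2$ are mutually orthogonal projections, $E^2=R_1+R_2$, and $R_jE+ER_j=E$. It follows that $R_1ER_1=0$ and $R(y_u)=(I+uE)R_1(I+uE)$. Hence $v=(\tau y_u,\omega)$ with $\tau\in\mathbb R$, $\omega=\alpha+uE\alpha$ and $R_1\alpha=\alpha$. Note that $R_1\omega=\alpha$ and $E\omega=E\alpha+u\alpha$.

Let $w=(x,\zeta)$. The functional $x_2-ux_1$ vanishes at $y_u$. Its value at $2\operatorname{Im}\Phi(\zeta,\omega)$ is
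$$\operatorname{Im}\langle\zeta,(E-2uR_1)\omega\rangle=\operatorname{Im}\langle\zeta,E\alpha-u\alpha\rangle .$$
Since $\langle E\alpha,\omega\rangle=u|\alpha|^2$ is real,
$$\theta(\zeta+\omega)-\theta(\zeta)=\operatorname{Im}\langle E\alpha,\zeta\rangle+\operatorname{Im}\langle\zeta,u\alpha\rangle .$$
These two quantities cancel. $\square$

By a *slice* of a function on $N$ we mean the function of $(x_1,x_2,x_3)$ obtained by fixing $(x',\zeta)$. For $\xi\in\mathbb R^3$ put
$$a_u(\xi)=\xi_1+u\xi_2+u^2\xi_3,\qquad \Gamma=\{\xi:\ a_u(\xi)\ge0\text{ for all }u\in\mathbb R\}.$$
Almost everywhere on $\Gamma$ we have $\xi_3>0$ and $\xi_2^2\le4\xi_1\xi_3$. Therefore
$$a_u(\xi)\ge\frac{(\xi_2+2u\xi_3)^2}{4\xi_3}. \tag{3.3}$$

**Lemma 3.2.** *Let $F\in\mathcal A$ and $y\in\overline\Omega$. Then*
$$F_y(x,\zeta)=\frac1\pi\int_{\mathbb R}F_0(x+\tau y,\zeta)\frac{d\tau}{1+\tau^2}, \tag{3.4}$$
*so that $\|F_y\|_{L^p(N)}\le\|F_0\|_{L^p(N)}$ for $p\ge1$.*

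*If $F_0\in L^2(N)$, almost every slice $G$ of $F_0$ has spectrum in $\Gamma$. The corresponding slice of $F_{y_u}$ is $\Pi_uG$, where $\Pi_u$ has Fourier multiplier $e^{-|a_u|}$.*

*Proof.* The function $\tau\mapsto F(x+i\Phi(\zeta,\zeta)+\tau y,\zeta)$ is bounded and continuous on the closed upper half-plane. It is holomorphic inside, as one sees by translating $F$ by $i\varepsilon e$ and letting $\varepsilon\to0$. This gives (3.4) and the multiplier.

If a slice $G$ is square integrable, its restriction to almost every line of direction $(1,u,u^2)$ belongs to the Hardy space of the half-plane. So $\widehat G=0$ almost everywhere on $\{a_u<0\}$. It remains to let $u$ run through the rationals. $\square$

### 3.3. A Besicovitch family of slabs

The next construction is of the random type used by Peres–Solomyak [24] and Bateman–Katz [4]. We give a proof, since we also need its higher moments.

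Attach to the finite binary words independent random variables $X_{\iota_1\dots\iota_j}$, uniform on $[-1,1]$. For $\iota\in\{0,1\}^n$ put
$$u_\iota=\sum_{j=1}^n2^{-j}\iota_j,\qquad c_\iota=\sum_{j=1}^n2^{-j}X_{\iota_1\dots\iota_j},$$
and let
$$W_n(\alpha,\beta)=\#\{\iota:\ |\beta-\alpha u_\iota-c_\iota|<2^{1-n}\}.$$

**Lemma 3.3.** *Let $n\ge1$.*

(i) *If $|\alpha|\le1$, then $\mathbb E\,|\{\beta:W_n(\alpha,\beta)>0\}|\le256/n$.*

(ii) *For every $\alpha\in\mathbb R$ and every integer $l\ge1$, $\mathbb E\int W_n(\alpha,\beta)^l\,d\beta\le C_l\,n^{l-1}$.*

*Proof.* We fix $\alpha$ and omit it from the notation. We have $W_0=\mathbf 1_{(-2,2)}$ and
$$W_{n+1}(\beta)=W_n'(2\beta-X_0)+W_n''(2\beta-\alpha-X_1), \tag{3.5}$$
where $W_n',W_n''$ are copies of $W_n$, and $W_n',W_n'',X_0,X_1$ are independent.

(i) Let $\gamma(\beta)$ be the probability that $W_n(\beta)>0$, and let $A_n=\int\gamma$. The function $\gamma$ is supported in $[-4,4]$. The density of $X_1-X_0$ is $\varrho(\beta)=\frac14(2-|\beta|)_+$. By (3.5) and inclusion–exclusion,
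$$A_{n+1}=A_n-\frac12\iint\gamma(\beta)\gamma(\beta')\varrho(\beta-\beta'-\alpha)\,d\beta\,d\beta'.$$
Divide $[-4,4]$ into 16 intervals of length $\frac12$. When $\beta$ and $\beta'$ lie in the same interval, the last factor is at least $\frac18$. The Cauchy–Schwarz inequality now gives $A_{n+1}\le A_n-A_n^2/256$. Hence $1/A_{n+1}\ge1/A_n+1/256$, which proves (i).

(ii) Let $M_l(n)=\mathbb E\int W_n^l$, so that $M_1(n)=4$. Since the density of $X_0$ is at most one, $\mathbb E\,W_n'(\beta-X_0)^j\le M_j(n)$ for every $\beta$. Expanding the $l$-th power of (3.5), we get
$$M_l(n+1)\le M_l(n)+\sum_{0<j<l}\binom lj M_j(n)M_{l-j}(n).$$
Induction on $l$ proves (ii). $\square$

Fix $1\le s<\infty$ and an integer $m\ge\dim N+2$. For $n\ge1$ put
$$\eta=2^{-n},\qquad B=n^{1/m},\qquad \mathcal U=\{j\eta/B:\ 0\le j<2^n\},\qquad d\rho=|J_0|^m|k_0|^2dw .$$
Given numbers $c_u\in[-1,1]$, $u\in\mathcal U$, define
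$$T_u=\{w\in N:|\psi_u(w)-c_u|<\eta\},\qquad O=\bigcup_{u\in\mathcal U}\{|\psi_u-c_u|<2\eta\},\qquad W=\sum_{u\in\mathcal U}\mathbf 1_{T_u}.$$
The sets $T_u$ and $O$ are invariant under translation in $x_3$, and $T_u$ is invariant under translation along $y_u$.

**Lemma 3.4.** *The numbers $c_u$ can be chosen so that*
$$\rho(O)\lesssim\frac1n,\qquad \Big(\int_NW^{s/2}d\rho\Big)^{1/s}\lesssim n^{\frac12-\frac1s}. \tag{3.6}$$

*Proof.* For $u=u_\iota/B$ take $c_u=c_\iota$. The function $W_n(x_1/B,\,x_2+\theta(\zeta))$ dominates $W$, and it is positive exactly on $O$.

By (3.2), $\rho\{|x_1|>B\}\lesssim B^{-m}=1/n$. Again by (3.2), integrating first in $x_2$, we have for every Borel function $\chi\ge0$
$$\int_N\chi(x_1,x_2+\theta(\zeta))\,d\rho\lesssim\iint\chi(\alpha,\beta)\frac{d\alpha\,d\beta}{1+\alpha^2}.$$
Fix an integer $l\ge s/2$. Lemma 3.3 gives $\mathbb E\rho(O)\lesssim1/n$ and $\mathbb E\int W^ld\rho\lesssim n^{l-1}$. By Markov's inequality, one realization satisfies both bounds, with larger constants. Since $W$ vanishes outside $O$, Hölder's inequality gives
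$$\int W^{s/2}d\rho\le\Big(\int W^ld\rho\Big)^{\frac s{2l}}\rho(O)^{1-\frac s{2l}}\lesssim n^{\frac s2-1}.\qquad\square$$

We keep this choice in the sequel. All sums over $u$ run through $\mathcal U$.

## 4. Carleson embeddings from $H^s(D)$ to $L^t(\mu)$

We first show that the slabs satisfy an $L^2$ Carleson estimate, whatever their positions.

**Proposition 4.1.** *There is a constant $C_0$ such that, for every $F\in\mathcal A$ with $F_0\in L^2(N)$,*
$$\sum_u\int_{T_u}|F_{y_u}|^2dw\le C_0B\int_N|F_0|^2dw .$$

*Proof.* It suffices to work on a slice $G$ as in Lemma 3.2. Fix $u$ and use the coordinates
$$(x_1,x_2,x_3)=\tau_1(1,u,u^2)+(0,\tau_2,\tau_3).$$
The dual coordinates are $(a_u,\xi_2,\xi_3)$, and both changes of variables have Jacobian one. The slice of $T_u$ is obtained by restricting $\tau_2$ to an interval of length $2\eta$.

By (3.3), for fixed $a_u$ and $\xi_3$, the spectrum of $G$ confines $\xi_2$ to an interval of length $4\sqrt{a_u\xi_3}$. Apply Plancherel's theorem in $(\tau_1,\tau_3)$ and the Cauchy–Schwarz inequality in $\xi_2$. For almost every $\tau_2$ this gives
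$$\iint|\Pi_uG|^2d\tau_1d\tau_3\lesssim\int_\Gamma\sqrt{a_u\xi_3}\,e^{-2a_u}|\widehat G|^2d\xi\lesssim\int_\Gamma\sqrt{\xi_3}\,e^{-a_u}|\widehat G|^2d\xi .$$
We use this bound for the part of $G$ with $\xi_3\le\eta^{-2}$, and Plancherel's theorem on all of $\mathbb R^3$ for the remaining part. We obtain
$$\int_{T_u}|\Pi_uG|^2\lesssim\int_\Gamma\min(1,\eta\sqrt{\xi_3})\,e^{-a_u}|\widehat G|^2d\xi .$$
The points of $\mathcal U$ are $\eta/B$ apart, so (3.3) yields
$$\sum_ue^{-a_u}\le\sum_ue^{-\xi_3(u+\xi_2/(2\xi_3))^2}\lesssim1+\frac B{\eta\sqrt{\xi_3}} .$$
The product of the last expression with $\min(1,\eta\sqrt{\xi_3})$ is at most $1+B$. $\square$

The second ingredient is the test on random sums of kernels. The passage to the limit in its proof is modelled on Y. Meyer's lemma in Fefferman's work on the ball multiplier [14]. That work was brought to bear on the Szegő projection of the Lie ball in [5].

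For $\kappa\in L^1(\mathbb R)$ and a function $G$ on $N$, we denote by $\kappa*G$ the convolution in the variable $x_3$.

**Proposition 4.2.** *Let $0<t\le1$, let $\kappa\in L^1(\mathbb R)$, and let $\Psi\in\mathcal A$ have no zeros on $\overline{\mathcal D}$. Put*
$$L_uh=(\Psi h)_{y_u}-\kappa*(\Psi h)_{y_u}.$$
*Suppose that*
$$\Big(\sum_u\int_{T_u}|L_uh|^tdw\Big)^{1/t}\le M\|h\|_s,\qquad h\in\mathcal A. \tag{4.1}$$
*Then $M\gtrsim n^{\frac1s-\frac12}$. The constant may depend on $\Psi$, but not on $\kappa$ or $n$.*

*Proof.* **Step 1: randomization.** Khinchine's inequality states that, for independent random signs $\epsilon_j$ and $0<q<\infty$,
$$\mathbb E\Big|\sum_j\epsilon_jz_j\Big|^q\simeq\Big(\sum_j|z_j|^2\Big)^{q/2}.$$
Apply (4.1) to a finite sum $h=\sum_j\epsilon_jh_j$. Raise to the power $t$, take expectations, and use $\mathbb E\|h\|_s^t\le(\mathbb E\|h\|_s^s)^{t/s}$. With (3.1), we get
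$$\Big(\sum_u\int_{T_u}\Big(\sum_j|L_uh_j|^2\Big)^{t/2}dw\Big)^{1/t}\lesssim M\Big(\int_N\Big(\sum_j|(h_j)_0|^2\Big)^{s/2}|k_0|^2dw\Big)^{1/s}. \tag{4.2}$$

**Step 2: the kernels.** For $u\in\mathcal U$ and $\varepsilon>0$ let $a=a(u,\varepsilon)=\pi_u+\varepsilon(e-\pi_u)\in\Omega$. For $v\in N$ consider the normalized Szegő kernel
$$k^{u,v}=|\det\delta_a|^{-1/2}\,k\circ\delta_a^{-1}\circ v^{-1}\in\mathcal A,$$
where the determinant is taken on $N$. Since $P(a)y_u=y_u$, for $y\in\{0,y_u\}$ we have
$$k^{u,v}_y(w)=|\det\delta_a|^{-1/2}\,k_y\big(\delta_a^{-1}(v^{-1}w)\big). \tag{4.3}$$
Choose continuous compactly supported functions $\chi_u$ with $0\le\chi_u\le\mathbf 1_{T_u}$. For the same two values of $y$, a change of variables gives
$$I_{u,y}^\varepsilon(w):=\int_N|k_y^{u,v}(w)|^2\chi_u(v)\,dv=\int_N\chi_u\big(w(\delta_av)^{-1}\big)|k_y(v)|^2dv. \tag{4.4}$$

Apply (4.2) to the functions $J^mk^{u,v}$, multiplied by the square roots of the weights in Riemann sums for the measures $\chi_u(v)dv$. On each $T_u$ keep only the kernels with that same index $u$. For fixed $\varepsilon$, all the functions involved are uniformly bounded and continuous in $v$. We may therefore refine the sums, using Fatou's lemma on the left and dominated convergence on the right. Since $|J_0|^{ms}\le|J_0|^m$, we obtain
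$$\Big(\sum_u\int_{T_u}\big\|L_u(J^mk^{u,v})(w)\big\|_{L^2(\chi_udv)}^t\,dw\Big)^{1/t}\lesssim M\Big(\int_N\Big(\sum_uI_{u,0}^\varepsilon\Big)^{s/2}d\rho\Big)^{1/s}. \tag{4.5}$$

**Step 3: the convolution term tends to zero.** Fix $u$ and $w=(x,\zeta)$, and put $\Theta=\Psi J^m$. The function
$$\tilde\kappa(\tau)=\kappa(\tau)\,\Theta_{y_u}(x-\tau e_2,\zeta)$$
is integrable and independent of $\varepsilon$. Put $z_\varepsilon=P(a)^{-1}e_2$. By (4.3),
$$\big\|\kappa*(\Theta k^{u,v})_{y_u}(w)\big\|_{L^2(dv)}=\Big\|\int_{\mathbb R}\tilde\kappa(\tau)\,k_{y_u}\big(\cdot-(\tau z_\varepsilon,0)\big)\,d\tau\Big\|_{L^2(N)}. \tag{4.6}$$
On the right, the Fourier transform of $k_{y_u}$ in the variable of $V$ is multiplied by $\widehat{\tilde\kappa}((\xi|z_\varepsilon))$.

As $\varepsilon\to0$ we have $\varepsilon^2z_\varepsilon\to P(e-\pi_u)e_2$. This limit is nonzero, because its trace is $(e_2|e-\pi_u)=1/(1+u^2)$. Hence $|(\xi|z_\varepsilon)|\to\infty$ for almost every $\xi\in V$. By the Riemann–Lebesgue lemma and dominated convergence, (4.6) tends to zero.

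**Step 4: conclusion.** As $\varepsilon\to0$, we have $\delta_a\to\delta_{\pi_u}$. So (4.4) converges boundedly to
$$I_{u,y}(w)=\int_N\chi_u\big(w(\delta_{\pi_u}v)^{-1}\big)|k_y(v)|^2dv .$$
Since $(\delta_{\pi_u}v)^{-1}=\delta_{\pi_u}(-v)$, Lemma 3.1 shows that $w(\delta_{\pi_u}v)^{-1}\in T_u$ exactly when $w\in T_u$. In particular $I_{u,0}\le\mathbf 1_{T_u}$. By Step 3, Fatou's lemma and (3.6), inequality (4.5) gives
$$\Big(\sum_u\int_{T_u}|\Theta_{y_u}|^t\,I_{u,y_u}^{t/2}\,dw\Big)^{1/t}\lesssim M\Big(\int_NW^{s/2}d\rho\Big)^{1/s}\lesssim Mn^{\frac12-\frac1s}.$$

Now let $\chi_u$ increase to the indicator of the open set $T_u$. On $T_u$, the function $I_{u,y_u}$ increases to $\|k_{y_u}\|_{L^2(N)}^2$, which is bounded below for $u\in[0,1]$.

Consider the part of $T_u$ on which all coordinates other than $x_2$ are bounded by one. It has measure $\simeq\eta$ and lies in a fixed compact set, where $|\Theta_{y_u}|\gtrsim1$. There are $1/\eta$ slabs, so the limit of the left side is $\gtrsim1$. $\square$

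*Proof of Theorem 2.1.* Let $\mathcal M$ be the set of compactly supported positive measures $\nu$ on $D$ such that $\int|f|^2d\nu\le\|f\|_2^2$ for all $f\in H^2$. We claim that, for $0<t\le1\le s<2$, the norms of the embeddings $H^s\to L^t(\nu)$, $\nu\in\mathcal M$, are unbounded.

Suppose they are at most $M_0$. Choose $m$ so large that $\frac1{mt}<\frac1s-\frac12$. For a compact set $K\subset N$ and $\varepsilon>0$, define a measure $\nu$ on $\mathcal D\cong D$ by
$$\int\chi\,d\nu=\frac1{C_0B}\sum_u\int_{T_u\cap K}\big(\chi|k|^2\big)_{y_u+\varepsilon e}\,dw .$$
For $f\in\mathcal P$, apply Proposition 4.1 to the translate of $kf$ by $i\varepsilon e$. Together with Lemma 3.2, this shows that $\nu\in\mathcal M$.

Let $\varepsilon\to0$ and let $K$ exhaust $N$. By Fatou's lemma, (4.1) holds with $\Psi=k^{2/t}$, $\kappa=0$ and $M=(C_0B)^{1/t}M_0$. Proposition 4.2 gives $n^{1/s-1/2}\lesssim n^{1/(mt)}$, which is false for large $n$. This proves the claim.

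List the rational pairs $(s,t)$ with $0<t\le1\le s<2$ as a sequence $(s_j,t_j)$ in which each pair occurs infinitely often. Choose $\nu_j\in\mathcal M$ so that $H^{s_j}\to L^{t_j}(2^{-j}\nu_j)$ has norm at least $j$, and put $\mu=\sum_j2^{-j}\nu_j$.

The measure $\mu$ is finite. The embedding $H^2\to L^2(\mu)$ is compact, since the partial sums have compact support and the Carleson constants of the tails tend to zero. By the closed graph theorem, $H^{s_j}\not\subset L^{t_j}(\mu)$ for every $j$. Both scales of spaces decrease as the exponent grows, so the same holds for all $0<s<2$ and $t>0$. $\square$

## 5. Hankel forms on $H^p(D)\times H^p(D)$

To reach exponents $p>2$, we show that high frequencies on the slabs are controlled by the boundary values on the small set $O$.

Fix a smooth function $\varphi$ with $\mathbf 1_{[-1/2,1/2]}\le\varphi\le\mathbf 1_{[-1,1]}$. For $\lambda>0$, let $Q_\lambda$ be the convolution in $x_3$ with multiplier $\varphi(\xi_3/\lambda)$. The $L^1$ norm of its kernel does not depend on $\lambda$. Both $Q_\lambda$ and $I-Q_\lambda$ are contractions on $L^2(T_u)$ and on $L^2(O)$.

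**Lemma 5.1.** *For each $n$ there is $\lambda>0$ such that, for every $F\in\mathcal A$ with $F_0\in L^2(N)$,*
$$\Big(\sum_u\int_{T_u}|(I-Q_\lambda)F_{y_u}|^2dw\Big)^{1/2}\le\|F_0\|_{L^2(O)}+n^{-1/2}\|F_0\|_{L^2(N)} .$$

*Proof.* By Minkowski's inequality it suffices to work on a slice $G$, with $\lambda$ independent of the slice. All norms in this proof are those of $L^2(\mathbb R^3)$.

Put $\delta=\eta/B$ and $H=(I-Q_\lambda)G$. The spectrum of $H$ lies in $\Gamma\cap\{\xi_3\ge\lambda/2\}$. Let $S_u$ be the operator with multiplier
$$\varphi\Big(\frac{\xi_2+2u\xi_3}{\delta\xi_3}\Big)\mathbf 1_{\{\xi_3\ge\lambda/2\}} .$$
For distinct $u\in\mathcal U$, these multipliers have disjoint supports up to null sets.

By (3.3), $a_u\ge\delta^2\lambda/32$ on the spectrum of $H-S_uH$. Moreover, $\Pi_u$ is an average of translations which preserve $T_u$. Therefore
$$\|\mathbf 1_{T_u}\Pi_uH\|\le e^{-\delta^2\lambda/32}\|G\|+\|S_u(\mathbf 1_OH)\|+\|\mathbf 1_{T_u}S_u(\mathbf 1_{O^c}H)\| .$$
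The middle terms satisfy
$$\sum_u\|S_u(\mathbf 1_OH)\|^2\le\|\mathbf 1_OH\|^2\le\|\mathbf 1_OG\|^2 .$$

After a Fourier transform in $x_3$, the operator $S_u$ becomes a convolution in $x_2$. Its kernel has modulus $\delta\xi_3|\check\varphi(\delta\xi_3x_2)|$ for $\xi_3\ge\lambda/2$, and is zero otherwise. For fixed $x_1$, the sets $T_u$ and $O^c$ are at least $\eta$ apart in $x_2$. By Young's inequality,
$$\|\mathbf 1_{T_u}S_u(\mathbf 1_{O^c}H)\|\le\|G\|\int_{|\tau|\ge\eta\delta\lambda/2}|\check\varphi(\tau)|\,d\tau .$$
The set $\mathcal U$ is finite, and both error coefficients tend to zero as $\lambda\to\infty$. $\square$

**Proposition 5.2.** *Let $2\le p<\infty$ and $1\le s<p$. There is no constant $M_0$ such that*
$$|\Lambda(h)|\le M_0\|\Lambda\|_{(p)}\|h\|_s \tag{5.1}$$
*for all $h\in\mathcal P$ and all $\Lambda$ with $\|\Lambda\|_{(p)}<\infty$.*

*Proof.* Choose $m$ so large that $\frac1{2m}<\frac1s-\frac1p$. Given $n$, take $\lambda$ from Lemma 5.1 and put
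$$L_uh=(I-Q_{4\lambda})(k^2J^{2m}h)_{y_u},\qquad \mathcal N(h)=\sum_u\int_{T_u}|L_uh|\,dw .$$
By Lemma 3.2 and (3.1), $\mathcal N(h)\lesssim2^n\|h\|_1$ for $h\in\mathcal A$.

Let $f,g\in\mathcal P$ with $\|f\|_p,\|g\|_p\le1$, and put $F=kJ^mf$ and $G=kJ^mg$. Then $\|F_0\|_{L^2(N)}\le1$. Hölder's inequality and (3.6) give
$$\|F_0\|_{L^2(O)}\le\rho(O)^{\frac12-\frac1p}\lesssim n^{\frac1p-\frac12}.$$
The same bounds hold for $G$.

Write $Q=Q_\lambda$ and $y=y_u$. The product $(QF_y)(QG_y)$ has its $x_3$-spectrum in $[-2\lambda,2\lambda]$, so it is annihilated by $I-Q_{4\lambda}$. Consequently
$$L_u(fg)=(I-Q_{4\lambda})\big[(F_y-QF_y)\,G_y+(QF_y)(G_y-QG_y)\big].$$
The operator $I-Q_{4\lambda}$ is bounded on $L^1(T_u)$, uniformly in $u$ and $\lambda$. We apply the Cauchy–Schwarz inequality to each product, jointly in $u$ and $w$. We estimate the high-frequency factor by Lemma 5.1 and the other by Proposition 4.1. This gives
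$$\mathcal N(fg)\lesssim B^{1/2}n^{\frac1p-\frac12}. \tag{5.2}$$

For measurable functions $\beta_u$ with $|\beta_u|\le1$, consider
$$\Lambda(h)=\sum_u\int_{T_u}\beta_u\,L_uh\,dw .$$
By (5.2), $\|\Lambda\|_{(p)}\lesssim B^{1/2}n^{1/p-1/2}$. If (5.1) holds, taking the supremum over the $\beta_u$ yields
$$\mathcal N(h)\lesssim M_0\,n^{\frac1{2m}+\frac1p-\frac12}\|h\|_s,\qquad h\in\mathcal P .$$
This extends to $h\in\mathcal A$, since $\mathcal P$ is dense in $H^s$ and $\mathcal N$ is continuous for the $H^1$ norm. Proposition 4.2, with $t=1$ and $\Psi=k^2J^{2m}$, now gives
$$n^{\frac1s-\frac12}\lesssim M_0\,n^{\frac1{2m}+\frac1p-\frac12}.$$
By the choice of $m$, this is false for large $n$. $\square$

*Proof of Theorem 2.2.* The functionals with $\|\Lambda\|_{(p)}<\infty$ form a Banach space $\mathcal X$. Say that $\Lambda$ has *finite degree* if it vanishes on all homogeneous polynomials of sufficiently large degree. Its Hankel form then has finite rank. Let $\mathcal X_0$ be the closure of these functionals in $\mathcal X$.

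Suppose that every element of $\mathcal X_0$ has a symbol in some $L^t(\sigma)$ with $t>p'$. Then $\mathcal X_0$ is the union of the closed, convex, symmetric sets
$$\{\Lambda\in\mathcal X_0:\ |\Lambda(h)|\le j\|h\|_{p-1/j}\ \text{for all }h\in\mathcal P\},\qquad j\ge1 .$$
By Baire's theorem, one of them contains a neighbourhood of zero. Thus (5.1) holds on $\mathcal X_0$ for some $M_0$ and some $1\le s<p$.

Now let $\Lambda\in\mathcal X$, and take its Fejér means with respect to the rotations $z\mapsto e^{i\tau}z$ of $D$. They have finite degree, their norms are at most $\|\Lambda\|_{(p)}$, and they converge to $\Lambda$ on each polynomial. So (5.1) holds on all of $\mathcal X$, contrary to Proposition 5.2.

Hence some $\Lambda\in\mathcal X_0$ has no symbol in any $L^t(\sigma)$ with $t>p'$. When $p=2$, choose a symbol $b\in L^2(\sigma)$ of $\Lambda$. Then $h_b$ is a norm limit of operators of finite rank, and is therefore compact. $\square$

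## 6. Weak factorization of functions in Hardy spaces of symmetric domains

*Proof of Theorem 2.3.* If $s\ge p$, the factorization $h=h\cdot1$ gives the inclusion.

Suppose that the inclusion holds for some $s<p$. It persists when $s$ is increased or $q$ is decreased, so we may assume that $s\ge1$ and $q=p$. By the closed graph theorem, $\|h\|_{H^p\odot H^p}\le C\|h\|_s$.

A functional $\Lambda$ of finite degree extends continuously to $H^1$. It can therefore be applied term by term to any representation $h=\sum_jf_jg_j$. This gives
$$|\Lambda(h)|\le\|\Lambda\|_{(p)}\|h\|_{H^p\odot H^p}\le C\|\Lambda\|_{(p)}\|h\|_s,\qquad h\in\mathcal P .$$
The inequality passes to $\mathcal X_0$. By the Hahn–Banach theorem, every element of $\mathcal X_0$ then has a symbol in $L^{s'}(\sigma)$. Since $s'>p'$, this is impossible for the functional found in the proof of Theorem 2.2. $\square$

*Proof of Corollary 2.4.* In the ball, (b) and (c) are proved in [12], and (d) in [15]. If $r\ge2$, they fail by Theorems 2.3, 2.2 and 2.1 respectively. $\square$

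*Proof of Corollary 2.5.* The norm of $H^p(\mathcal D)$ is $\sup_{y\in\Omega}\|F_y\|_{L^p(N)}$. For $1\le p<\infty$, Lemma 3.2 and (3.1) show that $f\mapsto k^{2/p}f$ extends from $\mathcal A$ to an isometry of $H^p(D)$ into $H^p(\mathcal D)$.

This isometry is onto. Indeed, each $F\in H^p(\mathcal D)$ is the norm limit, as $\varepsilon\to0$, of the standard approximants $F(z+i\varepsilon e,\zeta)\,\Delta(e-i\varepsilon z)^{-j}$ (see [9]). For large $j$ these belong to $k^{2/p}\mathcal A$, by the monotonicity of $|\Delta|$ noted in Section 3.1.

Since $k^{2/s}=k^{2/p}k^{2/q}$, the equality $H^s(\mathcal D)=H^p(\mathcal D)\odot H^q(\mathcal D)$ would imply the same equality on $D$. As $s<\min(p,q)$, Theorem 2.3 excludes it. $\square$
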